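\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb{A}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\OO}{\mathrm{O}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\bs}{\backslash}
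\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Congruence Hyperbolic Manifolds of Type II]
{On Minimal Hypersurfaces and Rigidity of Congruence Hyperbolic Manifolds of Type II}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the congruence hyperbolic $n$-manifolds defined by skew-Hermitian forms over quaternion division algebras. For $n\ge13$ we prove that every closed minimal hypersurface has area at least $c_n$ times the volume of the manifold, which yields real hyperbolic examples of systolic freedom. For $n\ge37$ the fundamental group has no non-abelian free quotient, and for $n\ge59$ the conformal and the projective structures are locally rigid. These results hold at every congruence level. They come from the vanishing of certain triple periods, which we prove by the theta correspondence.
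\end{abstract}
\maketitle

\section{Introduction}

Let $F$ be a totally real number field and $B$ a quaternion division algebra over $F$ that splits at all real places. Let $V$ be a skew-Hermitian space of dimension $m$ over $B$, and put $n=2m-1$. Assume that the isometry group of $V$ is $\OO(n,1)$ at one real place and is compact at the others. Its torsion-free congruence subgroups $\Gamma$ give closed hyperbolic manifolds $M=\Gamma\bs\HH^n$, which are said to be of type II. For $n\neq3,7$, an arithmetic hyperbolic $n$-manifold is commensurable either with one of these or with a manifold of type I, that is, one defined by a quadratic form (\cite{LM}, \cite{BBKS}).

Manifolds of type I contain totally geodesic hypersurfaces, which become embedded in congruence covers by the work of Millson (\cite{Mi}). This has three well-known consequences. First, deep congruence covers contain homologically non-trivial hypersurfaces whose area is an arbitrarily small fraction of the volume. Secondly, suitable congruence subgroups map onto non-abelian free groups, as Lubotzky showed in \cite{Lu}; see also \cite{BHW} for embeddings in right-angled groups. Thirdly, the bending construction of Johnson and Millson (\cite{JM}) deforms these groups in $\SO(n+1,1)$ and in $\SL_{n+1}(\R)$.

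Manifolds of type II contain no closed totally geodesic hypersurface. Nevertheless their deep congruence covers have positive first Betti number (\cite{Li}, \cite{LM}, \cite{RV}), and the theta series of \cite{Li} also supply infinitesimal conformal and projective deformations. One is thus led to ask whether the three phenomena above persist in type II. The second and third are cases of two long-standing problems on lattices in $\SO(n,1)$, namely to decide which of them have free quotients (\cite{Lu}) and which of them can be deformed (\cite{JM}, \cite{Ka}).

We settle these questions for congruence groups in large dimension, and all three answers are negative. Let $M=\Gamma\bs\HH^n$ be any congruence manifold of type II.
\begin{itemize}
\item If $n\ge13$, every closed minimal hypersurface of $M$ has area at least $c_n\vol(M)$, where $c_n>0$ depends only on $n$ (Theorem~\ref{thm:area}).
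\item If $n\ge37$, any two linearly independent classes in $H^1(M,\R)$ have non-zero cup product. Hence $\Gamma$ has no non-abelian free quotient (Theorem~\ref{thm:cup}).
\item If $n\ge59$, the group $\Gamma$ is locally rigid in $\SO(n+1,1)$, $\SO(n,2)$, $\SL_{n+1}(\R)$ and $\SU(n,1)$. Every non-zero infinitesimal deformation is obstructed at second order (Theorem~\ref{thm:rigid}).
\end{itemize}
We have not tried to optimise the bounds on $n$. Our method says nothing about non-congruence subgroups, so it does not decide whether $\Gamma$ has some subgroup of finite index with a non-abelian free quotient.

The closest earlier result to the first statement is due to Fr\k{a}czyk and Lowe (\cite{FL}). They combine monotonicity with a spectral gap to get linear lower bounds for minimal submanifolds of octonionic hyperbolic manifolds, and they note that totally geodesic hypersurfaces rule out such a bound for real hyperbolic manifolds in general. We use the same two tools. In our case, however, the spectral gap of Bergeron and Clozel (\cite{BC}) is $n-2$. This is exactly the eigenvalue created by a totally geodesic hypersurface, so the gap alone gives nothing. As to the second statement, non-vanishing of cup products is known from \cite{BC} after one of the classes is replaced by a Hecke translate on a finite cover. Here no translate is needed, and this is what restricts the quotients of $\Gamma$ itself.

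All three statements follow from one fact (Theorem~\ref{thm:triple}). Among the non-trivial representations in $L^2(\Gamma\bs\SO_0(n,1))$, consider those closest to the trivial one. Then the product of any three of their vectors has integral zero. To prove this, we show that the Arthur parameter of such a representation contains a factor $(\eta,2m-3)$ with $\eta$ a character. This factor produces a pole of the standard $L$-function, and the pole forces the representation to come from a Hermitian line over $B$ by the theta correspondence. The passage from a factor $(\eta,b)$ to a pole and then to a theta lift goes back to Kudla and Rallis (\cite{KR}). It was developed for orthogonal groups by Ginzburg, Jiang and Soudry (\cite{GJS}) and for unitary groups by Jiang and Wu (\cite{JW}), and was applied to manifolds of type I by Bergeron, Millson and M\oe glin (\cite{BMM}). We use the version for quaternionic groups due to Yamana (\cite{Y1}, \cite{Y2}). The vanishing then takes place at a prime where $B$ ramifies, because a sum of three Hermitian lines cannot be split there. No such prime exists in type I.

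In Section~\ref{sec:poles} we determine the relevant Arthur parameters and local components. In Section~\ref{sec:triple} we state the vanishing theorem, derive from it a formula for fourth moments, and prove the bound on areas. The vanishing theorem is proved in Section~\ref{sec:proof}. Cup products and deformations are treated in Section~\ref{sec:cup}.

\section{Poles of Certain $L$-functions}\label{sec:poles}

\subsection{Notation and set-up}\label{sec:notation}
Let $F,B,V$ be as in the introduction and let $\A$ be the adele ring of $F$. We assume throughout that $m\ge7$, that is, $n\ge13$. Let $\bG$ be the isometry group of $V$ and $\bG^0$ its identity component, which is an inner form of a quasi-split $\SO_{2m}$. The quotients $[\bG]=\bG(F)\bs\bG(\A)$ and $[\bG^0]$ are compact. Let $v_0$ be the real place with $\bG(F_{v_0})=\OO(n,1)$, and put $G=\SO_0(n,1)$ and $K=\SO(n)$.

Fix a place $w$ at which $B$ ramifies. It is necessarily finite. Since $B$ and $B_w$ are division algebras, we have $\bG(F)=\bG^0(F)$ and $\bG(F_w)=\bG^0(F_w)$. An anisotropic skew-Hermitian space over $B_w$ has dimension at most $3$ (\cite[Ch.~10]{Sc}), so $V_w$ has Witt index at least $2$. For a Hermitian space $W$ over $B_w$, let $\omega_W$ be the smooth Weil representation of $\bG(F_w)$ attached to $V_w\otimes W$ and a fixed additive character (\cite{Ku}).

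For a compact open subgroup $U$ of $\bG^0(\A_f)$, let $\Gamma(U)\subset G$ be the group of elements of $\bG^0(F)\cap U$ that lie in $G$ at $v_0$. From now on $\Gamma$ is a torsion-free discrete subgroup of $G$ containing some $\Gamma(U)$. We call $M=\Gamma\bs\HH^n$ a \emph{congruence manifold of type II}.

Write $\fg=\fk\oplus\fp$, and let $X_1,\dots,X_n$ be an orthonormal basis of $\fp$ for the metric of curvature $-1$. Put
\[
\Box=-\sum_{i=1}^nX_i^2 .
\]
For a representation $\tau$ of $K$ with highest weight $(\tau_1,\tau_2,\dots)$, let $c_\tau=\sum_i\tau_i(\tau_i+n-2i)$ be its Casimir eigenvalue. On vectors of type $\tau$ we have $\Box=c_\tau-\Omega$, where $\Omega$ is the Casimir element of $\fg$.

An irreducible unitary representation $J$ of $G$ is a quotient of the normalised induction of $|\cdot|^z\otimes\sigma$, where $\sigma$ is an irreducible representation of $\SO(n-1)$. Here either $z$ is imaginary, or $z>0$ and $J$ is the Langlands quotient. We call $s(J)=\operatorname{Re}z$ the \emph{exponent} of $J$. The trivial representation has exponent $m-1$. The element $\Omega$ acts on $J$ by $z^2-(m-1)^2+c_\sigma$, and $c_\tau\ge c_\sigma$ for every $K$-type $\tau$ of $J$. Hence
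\begin{equation}\label{eq:casimir}
\Box\ \ge\ (m-1)^2-s(J)^2\quad\text{on }J,
\end{equation}
with equality on $K$-fixed vectors when $s(J)>0$. The right-hand side is $n-2$ for $s(J)=m-2$, and is $2n-6$ for $s(J)=m-3$.

\subsection{Arthur parameters and standard $L$-functions}
We quote two results. The first is the weak transfer for inner forms, proved by Shin (\cite[\S2.5]{Sh}) following Arthur (\cite{Ar}). Its only hypothesis in \cite{Sh} is the weighted fundamental lemma, whose remaining cases are proved in the recent preprint \cite{HD}.

\begin{prop}\label{prop:transfer}
Let $\pi^0$ be an irreducible subrepresentation of $L^2([\bG^0])$. There is a self-dual formal sum $\psi=\boxplus_i(\tau_i,b_i)$, where $\tau_i$ is a unitary cuspidal representation of $\GL_{a_i}(\A)$ and $\sum_ia_ib_i=2m$, such that
\begin{equation}\label{eq:LS}
L^S(z,\pi^0\times\chi)=\prod_i\prod_{l=1}^{b_i}L^S\Big(z-\frac{b_i+1}{2}+l,\ \tau_i\otimes\chi\Big)
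\end{equation}
for every Hecke character $\chi$ and every sufficiently large finite set $S$ of places.
\end{prop}

The second is due to Yamana. It is contained in \cite[\S\S9--10]{Y2} and rests on the regularised Siegel--Weil formula of \cite{Y1}. We state only the part that we need. The complete $L$-function below is the product over all places of the local factors of the doubling method. These factors have no zeros and are multiplicative with respect to Langlands data.

\begin{prop}\label{prop:yamana}
Let $\pi$ be an irreducible subrepresentation of $L^2([\bG])$.
\begin{enumerate}
\item If $\chi$ is a Hecke character of finite order with $\chi^2\neq1$, then $L(z,\pi\times\chi)$ is entire.
\item If $L(z,\pi)$ has a pole at a real point $z_0>1/2$, then $z_0=m-j$ for an integer $j\ge0$. In this case $\pi_w$ is, up to a unitary character, a quotient of $\omega_W$ for a Hermitian space $W$ of dimension $j$ over $B_w$.
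\end{enumerate}
\end{prop}

\subsection{Representations with large exponent}
To see the size of the largest factor of $\psi$, we use the zero of $L^S$ that must cancel a pole of the archimedean factor. This replaces the comparison of exponents in \cite{BMM}. The integrality of the exponent in the next proposition goes back to \cite{BC}, and we include a proof.

\begin{prop}\label{prop:line}
Let $\pi^0$ be an irreducible subrepresentation of $L^2([\bG^0])$. Assume that $\pi^0_{v_0}|_G$ contains a non-trivial irreducible representation with exponent $s>m-3$. Then $s=m-2$, and $\pi^0_w$ is, up to a unitary character, a quotient of $\omega_W$ with $\dim W=1$.
\end{prop}

\begin{proof}
As $\bG(F)=\bG^0(F)$, the space $L^2([\bG])$ is induced from $L^2([\bG^0])$. Let $\pi$ be an irreducible summand of the representation induced from $\pi^0$. Then $\pi_v$ contains $\pi^0_v$ for every $v$, so $\pi$ and $\pi^0$ have the same partial $L$-functions. The component $\pi_{v_0}$ is the Langlands quotient attached to a representation $\epsilon|\cdot|^s\otimes\sigma$ of $\R^\times\times\OO(n-1)$, with $\epsilon^2=1$. Therefore $L(z,\pi_{v_0}\times\chi_{v_0})$ contains the factor $L(z-s,\epsilon\chi_{v_0})$. Let $\chi$ have finite order and $\chi^2\ne1$. The factor has a pole at $z=s$ if $\chi_{v_0}=\epsilon$, and at $z=s-1$ otherwise. By Proposition~\ref{prop:yamana}(1),
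\begin{equation}\label{eq:zero}
L^S(z_\chi,\pi^0\times\chi)=0,\qquad
z_\chi=\begin{cases}s&\text{if }\chi_{v_0}=\epsilon,\\ s-1&\text{otherwise.}\end{cases}
\end{equation}

Let $b$ be the largest of the $b_i$. By \cite{JS}, the product \eqref{eq:LS} has no zero at a real point $z\ge(b+1)/2$. Choosing $\chi$ with $\chi_{v_0}=\epsilon$, we obtain
\begin{equation}\label{eq:b}
b>2s-1>2m-7\ge m .
\end{equation}
Thus exactly one summand of $\psi$ has $b_i=b$, and it has the form $(\eta,b)$ with $\eta$ a character. Since $\psi$ is self-dual, $\eta^2=1$. We twist $\pi^0$ by the composite of $\eta$ with the spinor norm. This multiplies $\psi$ by $\eta$ and does not change $\pi^0_{v_0}|_G$. After choosing $\pi$ again, we may therefore assume that $\eta=1$.

Now $L^S(z,\pi^0)$ has a pole at $z=(b+1)/2$, and so has $L(z,\pi)$. By Proposition~\ref{prop:yamana}(2) we have $b=2m-2j-1$, and $\pi_w=\pi^0_w$ is, up to a unitary character, a quotient of $\omega_W$ with $\dim W=j$. By \eqref{eq:b}, $j\le2$. If $j=0$, then $\pi^0_w$ is a character. The spin group is non-compact at $w$, so strong approximation would make $\pi^0$ trivial on the image of the adelic spin group, and hence on $G$. This contradicts the assumption. Thus $j\in\{1,2\}$, and \eqref{eq:b} gives $s<m-1$.

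Suppose that $s$ is not an integer, and let $t\in(0,1)$ be its fractional part. The summands of $\psi$ other than $(1,b)$ have total degree at most $5$. Their factors in \eqref{eq:LS} do not vanish at $z_\chi$, because $z_\chi>m-4\ge3$. The summand $(1,b)$ contributes values $L^S(x,\chi)$ with $x\in t+\Z$. These are non-zero for $x>1$, and also for $x<0$ by the functional equation. Hence \eqref{eq:zero} implies that $L(t,\chi)=0$ for all $\chi$ of finite order with $\chi^2\ne1$. Fix one such character $\chi_0$ whose square ramifies at a finite place $u$. By Rohrlich's theorem (\cite{Ro}), there is a character $\chi_1$ of finite order, unramified at $u$, with $L(t,\chi_0\chi_1)\neq0$. This is a contradiction.

Therefore $s=m-2$. Then \eqref{eq:b} gives $b>2m-5$, so $j=1$.
\end{proof}

\section{Triple Periods and Minimal Hypersurfaces}\label{sec:triple}

\subsection{Odd and even functions}
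Let $Y=\Gamma\bs G$ be the oriented frame bundle of $M$. We write $\E$ for the integral against its invariant probability measure and $\|\cdot\|_p$ for the corresponding norms, with $\|\cdot\|=\|\cdot\|_2$. Functions on $Y$ are taken to be real, smooth and $K$-finite. Put
\[
\mu=2n-6 .
\]

Let $\cE\subset L^2(Y)$ be the closed span of the non-trivial irreducible subrepresentations with exponent greater than $m-3$. Each $K$-type has finite multiplicity in $\cE$, because $\Box$ is elliptic on the associated bundle over $M$. We call a function \emph{odd} if it lies in $\cE$, and \emph{even} if it is orthogonal to $\cE$. The names are explained by the following theorem.

\begin{thm}\label{thm:triple}
Let $M$ be a congruence manifold of type II with $n\ge13$.
\begin{enumerate}
\item Every irreducible subrepresentation of $\cE$ has exponent $m-2$.
\item If $f_1,f_2,f_3$ are odd, then $\E(f_1f_2f_3)=0$. In other words, the product of two odd functions is even.
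\end{enumerate}
\end{thm}

\begin{rmk}
We postpone the proof to Section~\ref{sec:proof}. The rest of this section and all of Section~\ref{sec:cup} use the arithmetic of $M$ only through this theorem.
\end{rmk}

By \eqref{eq:casimir}, an eigenfunction of $\Box$ with eigenvalue in $(0,\mu)$ is odd. By part (1), $\Box\ge n-2$ on functions of mean zero, and $\Box=n-2$ on odd functions fixed by $K$. Also by \eqref{eq:casimir}, the symmetric bilinear form
\[
Q(u,v)=\E(v\,\Box u)-\mu\big(\E(uv)-\E u\,\E v\big)
\]
is positive semi-definite on even functions. We write $Q(u)=Q(u,u)$, and we extend $Q$ to vector-valued functions by summing over orthonormal coordinates.

\subsection{Fourth moments}
The identity below is a form of the simplest sum rule of the geometric bootstrap (\cite{BH}; see also \cite{KMP}). Theorem~\ref{thm:triple} makes it useful, since all the products in it are even.

\begin{lemma}\label{lem:wick}
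Let $f_1,\dots,f_4$ satisfy $\Box f_i=\lambda f_i$. Then
\[
(3\mu-4\lambda)\,\E(f_1f_2f_3f_4)=\sum\Big(\mu\,\E(f_1f_a)\,\E(f_bf_c)-Q(f_1f_a,f_bf_c)\Big),
\]
where the sum is over the three partitions $\{1,a\}\cup\{b,c\}$ of $\{1,2,3,4\}$.
\end{lemma}

\begin{proof}
We have
\begin{equation}\label{eq:leibniz}
\Box(f_1f_a)=2\lambda f_1f_a-2\sum_iX_if_1\,X_if_a .
\end{equation}
Multiply by $f_bf_c$, sum over the three partitions and integrate. The result is
\[
6\lambda\,\E(f_1f_2f_3f_4)-2\sum_i\E\big(X_if_1\,X_i(f_2f_3f_4)\big)=4\lambda\,\E(f_1f_2f_3f_4).
\]
The lemma now follows from the definition of $Q$.
\end{proof}

\begin{cor}\label{cor:L4}
If $g$ is odd and fixed by $K$, then $\|g\|_4\le\sqrt2\,\|g\|$.
\end{cor}

\begin{proof}
Take $f_i=g$ and $\lambda=n-2$. Since $g^2$ is even, $Q(g^2)\ge0$. Hence $(2n-10)\|g\|_4^4\le3\mu\|g\|^4$, and $3\mu\le4(2n-10)$.
\end{proof}

\subsection{Minimal hypersurfaces and systoles}
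We allow singular and non-embedded hypersurfaces by working with varifolds.

\begin{thm}\label{thm:area}
For every odd $n\ge13$ there is a constant $c_n>0$ with the following property. If $M$ is a congruence $n$-manifold of type II, then every non-zero stationary integral $(n-1)$-varifold $\Sigma$ in $M$ has mass at least $c_n\vol(M)$.
\end{thm}

\begin{proof}
Let $A$ be the mass of $\Sigma$, and let $\widetilde\Sigma$ be its lift to $\HH^n$. Put $u(x,y)=\cosh d(x,y)$ and $k=u^{-n}$, and define
\[
f(x)=\int k(x,y)\,d\|\widetilde\Sigma\|(y).
\]
The mass of $\widetilde\Sigma$ in a ball of radius $r$ is $O(e^{(n-1)r})$, while $k$ and its derivatives are $O(e^{-nr})$ at distance $r$. So $f$ is a smooth positive function on $M$.

In the variable $y$, the Hessian of $u$ is $u$ times the metric. Hence, for a unit vector $N$,
\[
\nabla^2k(N,N)=-nk+n(n+1)u^{-n-2}\,du(N)^2\ge-nk .
\]
Taking $N$ normal to $\widetilde\Sigma$ gives $\tr\nabla^2k\ge\operatorname{div}_{\widetilde\Sigma}\nabla k-nk$. The divergence has integral zero by stationarity; the decay of $k$ allows us to cut off the vector field. The Laplacians of $k$ in $x$ and in $y$ agree. We conclude that
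\begin{equation}\label{eq:sub}
\Box f\le nf .
\end{equation}

Write $f=\E f+g+h$, with $g$ odd and with $h$ even of mean zero. By \eqref{eq:sub}, $\mu\|h\|^2\le\E(f\,\Box f)\le n\|f\|^2$. As $n/\mu\le2/3$, we get
\[
\tfrac13\|f\|^2\le(\E f)^2+\|g\|^2 .
\]
By Corollary~\ref{cor:L4}, $\|g\|^2=\E(fg)\le\sqrt2\,\|f\|_{4/3}\|g\|$. Thus
\[
\|g\|^2\le2\|f\|_{4/3}^2\le2\|f\|_1\|f\| .
\]
Since also $(\E f)^2\le\|f\|_1\|f\|$, we obtain
\begin{equation}\label{eq:spread}
\|f\|\le9\|f\|_1 .
\end{equation}

Unfolding gives $\int_Mf=C_1A$ with $C_1=\int_{\HH^n}k(x,y)\,dx$, and
\[
\int_Mf^2=\int_M\Big(\int_{\HH^n}k(x,y)f(x)\,dx\Big)\,d\|\Sigma\|(y).
\]
By the monotonicity formula, a unit ball centred on the support of $\widetilde\Sigma$ carries mass bounded below in terms of $n$. So $f$ is bounded below on such a ball, and $\int_Mf^2\ge C_2A$ with $C_2>0$ depending only on $n$. Now \eqref{eq:spread} reads $C_2A/\vol(M)\le81C_1^2A^2/\vol(M)^2$, which proves the theorem.
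\end{proof}

For $\Lambda=\Z$ or $\Z/q\Z$, let $\sys_i(M;\Lambda)$ be the least mass of an $i$-cycle that is non-zero in $H_i(M;\Lambda)$.

\begin{cor}\label{cor:systole}
For $M$ as in Theorem~\ref{thm:area}, we have $\sys_{n-1}(M;\Lambda)\ge c_n\vol(M)$. If $b_1(M)>0$, then there is $c>0$ such that the principal congruence covers $M'$ of $M$ of large volume satisfy
\[
\sys_1(M';\Lambda)\,\sys_{n-1}(M';\Lambda)\ \ge\ c\,\vol(M')\log\vol(M').
\]
\end{cor}

\begin{proof}
A non-zero homology class contains a mass-minimising cycle (\cite{Fe}), and the associated integral varifold is stationary. This gives the first assertion. The second follows because the injectivity radius of $M'$ grows at least logarithmically in the volume (see \cite{GL}).
\end{proof}

The condition $b_1(M)>0$ only serves to make both systoles finite. It holds at deep enough level by \cite{Li}, \cite{LM}, \cite{RV}.

\section{Proof of Theorem~\ref{thm:triple}}\label{sec:proof}

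We begin at the place $w$. The next lemma is a case of the non-occurrence of characters below the stable range (compare \cite{SZ}), and we give a direct proof.

\begin{lemma}\label{lem:local}
Let $W$ be a Hermitian space of dimension $3$ over $B_w$, and let $\xi$ be a unitary character of $\bG(F_w)$. Then $\Hom_{\bG(F_w)}(\omega_W,\xi)=0$.
\end{lemma}

\begin{proof}
Write $V_w=X\oplus V_0\oplus X^*$ with $X$ totally isotropic of dimension $2$. Put $\mathcal W=\Hom_{B_w}(X,W)$, which has dimension $24$ over $F_w$. We use the mixed model $\cS(\mathcal W)\otimes\cS_0$ of $\omega_W$. An element $a\in\GL(X)$ acts, up to a unitary character, by
\[
\varphi(x)\longmapsto|a|^{1/2}\varphi(x\circ a),
\]
where $|a|$ is the modulus of $a$ on $\mathcal W$. The subgroup $Z$ fixing $X^\perp$ pointwise is the additive group of Hermitian $2\times2$ matrices. It acts on the value at $x$ through the character given by the Gram matrix of $x$. Neither group acts on $\cS_0$.

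Let $\ell\in\Hom_{\bG(F_w)}(\omega_W,\xi)$. Fixing a vector of $\cS_0$, we get a distribution $\ell'$ on $\mathcal W$, and it suffices to show that $\ell'=0$. The elements of $Z$ are commutators, so $\xi|_Z=1$. Hence $\ell'$ is supported on the set $\mathcal N$ of those $x$ whose image is totally isotropic. Moreover $\ell'$ is an eigendistribution for the substitutions $x\mapsto x\circ a$. For a scalar $t\in F_w^\times$ the eigenvalue has absolute value $|t|^{-12}$.

Since $B_w$ is a division algebra and $\dim W=3$, a non-zero totally isotropic subspace of $W$ is a line. So $\mathcal N\smallsetminus\{0\}$ is fibred over the space of isotropic lines $l$. The fibres are the $\GL(X)$-orbits
\[
\Hom_{B_w}(X,l)\smallsetminus\{0\}\cong F_w^8\smallsetminus\{0\}.
\]
The commutator subgroup $\SL(X)$ is transitive on each fibre. An eigendistribution on a fibre is therefore a multiple of the Haar measure of $F_w^8$, for which the eigenvalue of $t$ is $|t|^{-8}$. Thus no fibre carries a non-zero distribution with the required eigenvalue. By the localisation principle (\cite[Thm.~6.9]{BZ}), $\ell'$ is supported at $0$. There the eigenvalue of $t$ is $1$, so $\ell'=0$.
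\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:triple}]
Both assertions may be checked on a finite cover, so we assume that $\Gamma=\Gamma(U)$. Let $G_c$ be the product of the compact groups $\bG^0(F_v)$ over the real places $v\ne v_0$. Then $\Gamma\bs(G\times G_c\times U)$ is open and closed in $[\bG^0]$. Pulling back and extending by zero, we get a $G$-equivariant embedding of $L^2(Y)$ in $L^2([\bG^0])$ that respects products.

An odd function becomes an automorphic form in this way. It is a finite sum of automorphic forms lying in irreducible representations $\pi^0$ that satisfy the assumption of Proposition~\ref{prop:line}. That proposition gives part (1).

For part (2), let $\pi_1^0,\pi_2^0,\pi_3^0$ be three such representations. Suppose that the integral over $[\bG^0]$ of a product of three automorphic forms, one from each, is non-zero. Then $\pi^0_{1,w}\otimes\pi^0_{2,w}\otimes\pi^0_{3,w}$ has a non-zero $\bG(F_w)$-invariant linear form. By Proposition~\ref{prop:line}, this representation is, up to a unitary character, a quotient of $\omega_{W_1}\otimes\omega_{W_2}\otimes\omega_{W_3}$ for three Hermitian lines $W_i$. The last tensor product is $\omega_{W_1\oplus W_2\oplus W_3}$, again up to a unitary character. This contradicts Lemma~\ref{lem:local}.
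\end{proof}

\section{Certain Cup Products and Local Rigidity}\label{sec:cup}

\subsection{Harmonic forms and exact forms}
Let $E$ be an irreducible finite-dimensional real representation of $G$, with Casimir eigenvalue $c_E$. An $E$-valued $p$-form on $M$ is a $K$-equivariant function $Y\to\wedge^p\fp^*\otimes E$. By Kuga's lemma (\cite[Ch.~II, \S2]{BW}), the Hodge Laplacian preserves each $K$-isotypic summand of the target, and on the summand of type $\tau$ it is
\begin{equation}\label{eq:kuga}
\Delta=\Box+c_E-c_\tau .
\end{equation}
We call a form even if all its coordinates are even. The operators $d$ and $d^*$ commute with the projection onto $\cE$.

Let $V_k$ and $S^k$ be the spaces of traceless symmetric $k$-tensors on $\R^{n,1}$ and on $\R^n$ respectively. Then $V_k|_K=\bigoplus_{j\le k}S^j$. We have $c_{V_k}=k(k+n-1)$ and $c_\fg=2n-2$. The following description of harmonic forms is well known.

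\begin{lemma}\label{lem:harmonic}
Let $k\in\{0,1,2\}$. A harmonic $V_k$-valued $1$-form $\phi$ takes its values in $S^{k+1}\subset\fp^*\otimes S^k$, and $\Box\phi=(n+k-1)\phi$. In particular its coordinates are odd.
\end{lemma}

\begin{proof}
By \eqref{eq:kuga}, the component of type $\tau$ is an eigenfunction of $\Box$ with eigenvalue $c_\tau-c_{V_k}$. The type $S^{k+1}$ occurs once and gives $n+k-1<\mu$. For $k=0$ there is no other type. For $k\ge1$ the other types have $c_\tau\le c_{(k,1)}$, so their eigenvalues are at most $n-k-3<n-2$. These components are therefore constant. A non-zero constant component has trivial type, and its eigenvalue would then be $-c_{V_k}\neq0$. So they vanish.
\end{proof}

\begin{lemma}\label{lem:exact}
Let $R$ be an even exact $2$-form with values in $E$.
\begin{enumerate}
\item If $E=\R$, then $Q(R)\ge(n-3)\|R\|^2$.
\item Let $E=\fg$, and assume that the values of $R$ are algebraic curvature tensors in $\wedge^2\fp^*\otimes\fk$. Then
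\[
Q(R)\ge(n-1)\|R\|^2-8\|\Ric\|^2 ,
\]
where $\Ric$ is the Ricci contraction of $R$, and squared norms are sums of squares over all indices.
\end{enumerate}
\end{lemma}

\begin{proof}
We first check that $\Delta\ge n-5$ on even $E$-valued $1$-forms. In both cases every type $\tau$ in $\fp^*\otimes E$ satisfies $c_\tau-c_E\le n-1$; for $E=\fg$ the extreme type is $(2,1)$, with $c_\tau=3n-3$. A component of non-trivial type has mean zero, so there $\Delta\ge\mu-(n-1)=n-5$. The trivial type occurs only for $E=\fg$, and there $\Delta\ge2n-2$.

Write $R=d\beta$ with $\beta$ coexact. Then $\beta$ is even, and for the Hodge inner products
\[
\langle\Delta R,R\rangle=\langle\Delta\beta,\Delta\beta\rangle\ge(n-5)\langle\Delta\beta,\beta\rangle=(n-5)\langle R,R\rangle .
\]
By \eqref{eq:kuga} and the definition of $Q$, it follows that
\[
Q(R)\ge\sum_\tau(n-5-\mu+c_\tau-c_E)\|R_\tau\|^2 .
\]
In case (1) the only type has $c_\tau=2n-4$, which gives the claim. In case (2) the types are $(2,2)$, $(2)$ and $(0)$, with $c_\tau=4n-4$, $2n$ and $0$. So the right-hand side equals
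\[
(n-1)\|R\|^2-(2n-4)\|R_{(2)}\|^2-(4n-4)\|R_{(0)}\|^2 .
\]
Let $\Ric_0$ be the traceless part of $\Ric$. The standard decomposition of a curvature tensor gives $|R_{(2)}|^2=\frac4{n-2}|\Ric_0|^2$ and $|R_{(0)}|^2=\frac2{n(n-1)}(\tr\Ric)^2$. Hence the two subtracted terms add up to $8\|\Ric\|^2$.
\end{proof}

\subsection{Certain quadratic tensors}
We treat three cases together. In each of them we have an array $\phi=(\phi_{iac})$ of functions on $Y$, scaled so that $\E|\phi|^2=1$.
\begin{itemize}
\item Case $k=0$. Take non-zero harmonic $1$-forms $\alpha_1,\alpha_2$ that are orthogonal and of equal norm. Put $\phi_{ia}=\alpha_a(X_i)$ for $a=1,2$. The index $c$ is absent.
\item Case $k=1$. Take a non-zero harmonic $V_1$-valued $1$-form. It is a traceless symmetric matrix $(\phi_{ia})$. The index $c$ is absent.
\item Case $k=2$. Take a non-zero harmonic $V_2$-valued $1$-form. It is a traceless symmetric $3$-tensor $(\phi_{iac})$.
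\end{itemize}
By Lemma~\ref{lem:harmonic}, the entries are odd and have eigenvalue $\lambda=n+k-1$. Define
\[
T_{iajb}=\sum_c\phi_{iac}\phi_{jbc},\qquad T'_{iajb}=T_{ibja},\qquad R_{ijab}=T_{iajb}-T'_{iajb}.
\]
All three tensors are even, by Theorem~\ref{thm:triple}. For $k=0$, the non-zero blocks of $R$ are the components of $\pm\alpha_1\wedge\alpha_2$, and we identify $R$ with this form. For $k=1,2$, the tensor $R$ is an algebraic curvature tensor. We view it as a $2$-form in the indices $i,j$ with values in $\fk\subset\fg$.

\begin{prop}\label{prop:nonexact}
The form $R$ is not exact, provided that $n\ge37$ for $k=0$, $n\ge29$ for $k=1$, and $n\ge59$ for $k=2$.
\end{prop}

\begin{proof}
Put $P=\|T\|^2$ and $P'=\E\langle T,T'\rangle$, so that $\|R\|^2=2(P-P')$.

We first bound the mean $\E T$, which is a $K$-invariant tensor. For $k=0$ it equals $\delta_{ij}\delta_{ab}/2n$, so $|\E T|^2=1/2n$. For $k=1,2$ it is a scalar endomorphism of $S^2$ with trace $1$, so $|\E T|^2=1/\dim S^2\le2/n^2$. For $k\le1$ we have $P=\E|\phi|^4\ge1$. For $k=2$, the quantity $|T|^2$ is the squared norm of the $n\times n$ matrix $(\sum_{i,a}\phi_{iac}\phi_{iad})_{c,d}$. This matrix has trace $|\phi|^2$, so $P\ge1/n$. Hence
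\begin{equation}\label{eq:mean}
\mu|\E T|^2\le\kappa P,\qquad\kappa=1,\,1,\,4\quad\text{for }k=0,\,1,\,2 .
\end{equation}

Next we bound $Q(T)$. Regard $T$ as a matrix with rows $(i,a)$ and columns $(j,b)$. By \eqref{eq:leibniz}, $\Box T=2\lambda T-2D$, where $D_{iajb}=\sum_{c,l}X_l\phi_{iac}\,X_l\phi_{jbc}$. Both $T$ and $D$ are Gram matrices, so $\langle T,D\rangle\ge0$. Therefore $Q(T)\le(2\lambda-\mu)P+\mu|\E T|^2$, that is,
\begin{equation}\label{eq:QT}
Q(T)\le qP,\qquad q=5,\,7,\,12\quad\text{for }k=0,\,1,\,2 .
\end{equation}
We have $Q(T')=Q(T)$, and $Q$ is positive semi-definite on even functions. It follows that
\begin{equation}\label{eq:QR}
|Q(T,T')|\le qP,\qquad Q(R)\le4qP .
\end{equation}

Now we bound $P'$, by applying Lemma~\ref{lem:wick} to each term of
\[
P'=\sum\E(\phi_{iac}\,\phi_{jbc}\,\phi_{ibd}\,\phi_{jad}).
\]
The partition that pairs the first two factors contributes
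\[
\mu\langle\E T,\E T'\rangle-Q(T,T')\le(\kappa+q)P .
\]
For $k=2$ the three partitions contribute equally, because $\phi$ is symmetric. For $k\le1$ the other two contribute $\mu|\E A|^2-Q(A)\le\mu|\E A|^2$, where $A$ is the matrix $\phi\,{}^t\phi$ or ${}^t\phi\,\phi$. Here $\E A$ is a scalar matrix with trace $1$. Thus $|\E A|^2=1/n$, except for the $2\times2$ matrix ${}^t\phi\,\phi$ in the case $k=0$, where $|\E A|^2=1/2$. Using $P\ge1$ for $k\le1$, we obtain:
\[
\begin{array}{lll}
k=0:\ &(2n-14)P'\le(n+5)P,\quad&\|R\|^2\ge\dfrac{n-19}{n-7}\,P;\\[10pt]
k=1:\ &(2n-18)P'\le12P,&\|R\|^2\ge\dfrac{2(n-15)}{n-9}\,P;\\[10pt]
k=2:\ &(2n-22)P'\le48P,&\|R\|^2\ge\dfrac{2(n-35)}{n-11}\,P.
\end{array}
\]

Finally, for $k=1,2$ we have $\Ric_{jb}=-\sum_{i,c}\phi_{ijc}\phi_{ibc}$, since $\phi$ is traceless. For $k=1$ this gives $|\Ric|^2=\tr\phi^4\le|T|^2$, and for $k=2$ it gives $|\Ric|^2=|T|^2$. So $\|\Ric\|^2\le P$.

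Suppose that $R$ is exact. Comparing Lemma~\ref{lem:exact} with \eqref{eq:QR} and dividing by $P$, we find in the three cases
\begin{gather*}
\frac{(n-3)(n-19)}{n-7}\le20,\qquad
\frac{(n-1)(n-15)}{n-9}\le18,\\
\frac{(n-1)(n-35)}{n-11}\le28 .
\end{gather*}
These inequalities fail for $n\ge37$, $n\ge29$ and $n\ge59$ respectively.
\end{proof}

\subsection{Free quotients and deformations}
We can now prove the two remaining statements of the introduction.

\begin{thm}\label{thm:cup}
Let $M=\Gamma\bs\HH^n$ be a congruence manifold of type II with $n\ge37$. If $\alpha_1,\alpha_2\in H^1(M,\R)$ are linearly independent, then $\alpha_1\cup\alpha_2\neq0$. Consequently $\Gamma$ has no non-abelian free quotient, and it does not embed in a right-angled Artin group.
\end{thm}

\begin{proof}
A change of basis in the span of $\alpha_1,\alpha_2$ multiplies their cup product by a non-zero scalar. So we may assume that their harmonic representatives are orthogonal and of equal norm, and Proposition~\ref{prop:nonexact} applies with $k=0$. A surjection from $\Gamma$ onto a free group of rank two would give two independent classes with zero cup product. Finally, every non-abelian subgroup of a right-angled Artin group maps onto such a free group (\cite{AM}).
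\end{proof}

Let $H$ be a Lie group containing $G$. We say that $\Gamma$ is \emph{locally rigid} in $H$ if every homomorphism $\Gamma\to H$ close enough to the inclusion is conjugate to it.

\begin{thm}\label{thm:rigid}
Let $M=\Gamma\bs\HH^n$ be a congruence manifold of type II. Assume one of the following.
\begin{enumerate}
\item $n\ge29$, and $H$ is $\SO(n+1,1)$ or $\SO(n,2)$.
\item $n\ge59$, and $H$ is $\SL_{n+1}(\R)$ or $\SU(n,1)$.
\end{enumerate}
Then $[z,z]\neq0$ in $H^2(\Gamma,\fh)$ for every non-zero $z\in H^1(\Gamma,\fh)$, and $\Gamma$ is locally rigid in $H$.
\end{thm}

\begin{proof}
We have $\fh=\fg\oplus\fm$ with $[\fm,\fm]\subset\fg$. Here $\fm\cong V_k$, with $k=1$ in case (1) and $k=2$ in case (2). By the Calabi--Weil theorem, $H^1(\Gamma,\fg)=0$. So $z$ is represented by a non-zero harmonic $V_k$-valued form $\phi$. By Lemma~\ref{lem:harmonic}, $\phi(X_i)$ lies in $S^k\subset\fm$. Up to a non-zero constant, the bracket $S^k\times S^k\to\fk$ is the exterior product of vectors for $k=1$, and the commutator of symmetric matrices for $k=2$. In both cases $[\phi(X_i),\phi(X_j)]$ is a fixed non-zero multiple of the matrix $(R_{ijab})_{a,b}$. By Proposition~\ref{prop:nonexact}, $[z,z]$ is non-zero in $H^2(\Gamma,\fg)$, which is a direct summand of $H^2(\Gamma,\fh)$.

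It remains to deduce local rigidity. Fix a finite presentation of $\Gamma$ with generators $\gamma_1,\dots,\gamma_r$. A homomorphism near the inclusion has the form $\gamma_i\mapsto\exp(u_i)\gamma_i$ with $u\in\fh^r$ small. The relations take the form
\[
\ell(u)+\ell_2(u)+O(|u|^3)=0,
\]
where $\ell$ is linear and $\ell_2$ is quadratic. The kernel of $\ell$ is the space of cocycles. For a cocycle $z$, we have $\ell_2(z)\in\operatorname{im}\ell$ if and only if $[z,z]=0$ in $H^2(\Gamma,\fh)$, since both conditions say that $z$ extends to a deformation of second order. By the implicit function theorem, we may conjugate the homomorphism so that $u$ is small and lies in a fixed complement of the space of coboundaries.

If $\Gamma$ is not locally rigid, there is a sequence of non-zero solutions $u\to0$ in this complement. Along a subsequence, $u/|u|$ tends to a cocycle $z$ that is not a coboundary. Then $\ell_2(z)=-\lim\ell(u)/|u|^2$ lies in $\operatorname{im}\ell$. Hence $[z,z]=0$, contrary to the first part.
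\end{proof}

\begin{rmk}
By the Ehresmann--Thurston principle, the cases $\SO(n+1,1)$ and $\SL_{n+1}(\R)$ say that the hyperbolic structure is an isolated point in the deformation spaces of flat conformal and of real projective structures on $M$. Combined with \cite{Mi} and \cite{JM}, this gives the following criterion. A closed congruence arithmetic hyperbolic manifold of dimension at least $59$ has a congruence cover on which one of these structures deforms if and only if it contains an immersed closed totally geodesic hypersurface.
\end{rmk}

\end{document}
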